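\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ran}{ran}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Universal Superexponential Dissipation\\ for the Advection--Diffusion Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct incompressible flows on the torus $\T^d$, $d\ge2$, uniformly analytic in space and uniformly smooth in time, under which every mean-zero solution of the advection--diffusion equation decays faster than any exponential. This answers a question of Rowan. The flow can be taken stationary and ergodic, with top Lyapunov exponent $-\infty$ for a residual set of diffusivities. The proof rests on the diagonalization of a shear flow and on two Carleman-type estimates.
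\end{abstract}

\section{Introduction and the main result}

In 1959, G.~K.~Batchelor \cite{Ba} argued that a smooth flow cannot stir a diffusing scalar much below the scale at which stretching and diffusion balance. Miles and Doering \cite{MD} gave numerical evidence that this scale limits the long-time decay of solutions to
\begin{equation}\label{ad}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,\qquad \operatorname{div}u=0
\qquad\text{in }(0,\infty)\times\T^d ,
\end{equation}
so that the decay should be at most exponential. For a smooth steady flow, some mean-zero solution does decay only exponentially, by the spectral theory of elliptic operators (\cite{Ag}).

Time-dependent flows have been studied more recently. Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} proved that the top Lyapunov exponent of \eqref{ad} is finite when $u$ solves the two-dimensional Navier--Stokes equations with non-degenerate noise. For white-in-time flows, see \cite{CC,St}. In the opposite direction, Rowan \cite{Ro} constructed flows for which a \emph{particular} solution decays superexponentially. His flows are bounded for $d=2$, Lipschitz for $d=3$, and smooth in space for $d=4$. He asked (\cite[Section 1.2]{Ro}) whether there is a \emph{universal} such flow, that is, one that dissipates all mean-zero data superexponentially. Likewise, it is pointed out in \cite[Section 1.1]{CC} that no smooth velocity field with top Lyapunov exponent $-\infty$ is known. This collapse of the spectrum has been found for pulsed diffusions (\cite{FI}), for abstract compact cocycles (\cite{BC}), and for parabolic systems with matrix coefficients (\cite{KZ}). Our purpose is to show that it occurs for \eqref{ad} itself.

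Let $\T=\R/2\pi\Z$. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the $L^2$ inner product and norm, and $L^2_0$ for the real mean-zero functions in $L^2(\T^d)$. Denote by $S^\kappa_u(t)$ the operator $\theta(0)\mapsto\theta(t)$ on $L^2_0$. Vector fields are measured in the analytic norm
$$
|v|_*=\sum_{p\in\Z^d}e^{|p|}|\hat v(p)|,\qquad v(x)=\sum_p \hat v(p)e^{ip\cdot x}.
$$
Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put $A=10^8$ and $C_j=3A\,j!\sup|\chi^{(j)}|$. Our flows satisfy
\begin{equation}\label{bd}
\sup_{t}|\partial_t^ju(t)|_*\le C_j,\qquad j=0,1,2,\dots
\end{equation}

We prove the following result.

\begin{theorem}\label{main}
Let $d\ge2$ and let $D_0\subset(0,1]$ be countable. There exist a dense $G_\delta$ subset $D$ of $(0,1]$ containing $D_0$, and a stationary ergodic random divergence-free field $u$ on $\R\times\T^d$ whose samples satisfy \eqref{bd}, such that almost surely
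\begin{equation}\label{col}
\lim_{t\to\infty}\frac1t\log\|S^\kappa_u(t)\|_{L^2_0\to L^2_0}=-\infty\qquad\text{for every }\kappa\in D.
\end{equation}
In particular, for every $\kappa>0$ there is a deterministic divergence-free field with $|\partial_t^ju|_*\le C_j\kappa^{j+1}$ for all $j$, for which the limit in \eqref{col} is $-\infty$.
\end{theorem}

The last assertion follows by taking $D_0=\{1\}$, choosing a sample, and replacing $u(t)$ by $\kappa u(\kappa t)$. By the energy identity, \eqref{col} implies that the time average of $\|\nabla\theta\|^2/\|\theta\|^2$ tends to infinity for every nonzero mean-zero solution. Thus no solution stays at the Batchelor scale. The proof gives no explicit rate in \eqref{col}, and we make no claim for $\kappa\notin D$.

\begin{remark}
A speed of order $\kappa$ is necessary. Suppose that $\sup|u|\le\kappa/2$. Let $a$ and $b$ be the norms of the parts of $\theta$ with frequencies $|p|=1$ and $|p|>1$. Then
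$$
\tfrac12(a^2-b^2)'\ge-\kappa a^2+2\kappa b^2-\kappa ab\ge-\tfrac32\kappa(a^2-b^2),
$$
and hence $\|S^\kappa_u(t)\|\ge e^{-3\kappa t/2}$.
\end{remark}

The difficulty is to act on arbitrarily many modes at once with a bounded velocity. Part of our argument resembles the scheme of Calder\'on \cite{Ca}, as used by Liu and Zhang \cite{LZ} for stochastic equations: diagonalize the equation into factors with a skew-symmetric part and an elliptic symmetric part, and prove a weighted estimate for each factor. Our field is built sample by sample, so no It\^o terms arise. A scalar weight gives the classical backward uniqueness, which lets flows act on planes of any finite dimension. An operator weight, realized by a complex deformation in the manner of Aguilar and Combes \cite{AC}, turns the skew part into a positive term. It shows that one shear flow of fixed amplitude reorders the decay rates at arbitrarily high frequencies. From this we deduce that any finite-dimensional plane can be steered to a degenerate position relative to any other (Proposition \ref{key}), which is the main new step. The passage from there to fast decay adapts the exchange of Oseledets directions due to Ma\~n\'e and Bochi \cite{Bo}, in the form used for matrix products by Bochi and Morris \cite{BM}.

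\section{Admissible flows}

In this section we introduce the flows to be used and study their action on planes. Unless stated otherwise, $d=2$, $\kappa=1$, and the coordinates are $(x,y)$.

Let $\V$ be the space of fields $\nabla^\perp\psi=(-\psi_y,\psi_x)$, where $\psi$ is a real trigonometric polynomial that is even under $(x,y)\mapsto(-x,-y)$. For such fields, \eqref{ad} preserves the even and the odd subspace of $L^2_0$. We let $H$ be either one of these two subspaces. It has the orthogonal basis
$$
c_{m,n},\qquad m\ge1,\ n\in\Z,\quad\text{or}\quad m=0,\ n\ge1,
$$
where $c_{m,n}=\cos(mx+ny)$ in the even case and $c_{m,n}=\sin(mx+ny)$ in the odd case. Let $1=\gamma_1=\gamma_2<\gamma_3\le\cdots$ be the eigenvalues of $-\Delta$ on $H$.

\begin{definition}
A \emph{path} of length $T>0$ from $v$ to $v'$ is a smooth map $u$ from $\R$ into a finite-dimensional subspace of $\V$ that satisfies \eqref{bd}, equals $v$ for $t\le0$, and equals $v'$ for $t\ge T$. Its \emph{operator} is $S^1_u(T)|_H$. A \emph{loop} is a path from $0$ to $0$. We use the same letter for a path and its operator.
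\end{definition}

Paths can be concatenated. If $|v|_*$, $|v'|_*$ and $|v-v'|_*$ are at most $3A$, then $v+\chi(t)(v'-v)$ is a path of length one, called the \emph{ramp} from $v$ to $v'$. Put $\beta(t)=\chi(t)-\chi(t-1)$. This function is nonnegative, is supported in $[0,2]$, and has integral one.

The operator of a path is a compact contraction. It depends analytically, in operator norm, on $u\in L^\infty$. This follows from the Duhamel series and the bound $\|\nabla e^{t\Delta}\|\le t^{-1/2}$. Its injectivity is classical (\cite{LM}). We derive it from the following noise-free counterpart of \cite[Proposition 3.1]{LZ}.

\begin{proposition}\label{car1}
Let $u$ be smooth and divergence-free, with $|\nabla u|\le g$ for a constant $g\ge1$. Let $\ell(t)=\mu e^{3gt}$, $\mu\ge1$. Then every smooth real $z$ with $z(0)=z(T)=0$ satisfies
$$
\mu\int_0^Te^{2\ell}\|z\|^2dt\le\int_0^Te^{2\ell}\|z_t+u\cdot\nabla z-\Delta z\|^2dt .
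$$
\end{proposition}

\begin{proof}
Put $w=e^\ell z$ and $N=-\Delta-\ell'$. The right side equals $\int\|(w_t+u\cdot\nabla w)+Nw\|^2dt$. We have $2\int\la w_t,Nw\ra dt=\int\ell''\|w\|^2dt$ and
$$
2\la u\cdot\nabla w,Nw\ra\ge-2g\|\nabla w\|^2=-2g\la Nw,w\ra-2g\ell'\|w\|^2
\ge-\|Nw\|^2-(g^2+2g\ell')\|w\|^2 .
$$
It remains to note that $\ell''-2g\ell'-g^2=g^2(3\ell-1)\ge\mu$.
\end{proof}

\begin{corollary}\label{inj}
The operator of a path is injective, and so is its adjoint.
\end{corollary}

\begin{proof}
Let $\theta(T)=0$ and $0<\tau<T$. Take $z=\chi(2t/\tau-1)\theta$. Since $\ell$ increases, $\mu\int_\tau^T\|\theta\|^2dt$ is bounded as $\mu\to\infty$. Hence $\theta=0$ on $[\tau,T]$, and $\tau$ is arbitrary. The adjoint is the operator of the field $-u(T-t)$.
\end{proof}

A $k$-dimensional subspace of $H$ is called a \emph{$k$-plane}. Oriented $k$-planes are identified with unit vectors $e_1\wedge\dots\wedge e_k$ of the Hilbert space $\wedge^kH$. They form a closed set, on which injective bounded operators act continuously. Two $k$-planes, with bases $(e_i)$ and $(f_j)$, are \emph{in duality} if $\det(\la e_i,f_j\ra)\ne0$.

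\begin{lemma}\label{dual}
For any $k$-planes $E$ and $F$, there is a loop $R$ such that $RE$ and $F$ are in duality.
\end{lemma}

\begin{proof}
Let $r$ be the largest rank of $(\la Re_i,f_j\ra)$ over all loops, and let $R$ attain it. Suppose that $r<k$. For a small $\sigma>0$, replace $e_i$ by $e^{\sigma\Delta}Re_i$ and $f_j$ by $e^{\sigma\Delta}f_j$. Both families are now real analytic, and they are still linearly independent by Corollary \ref{inj}. The matrix $(\la R'e_i,f_j\ra)$ has rank at most $r$ for every loop $R'$, and $(\la e_i,f_j\ra)$ has rank $r$. After a change of bases, the latter matrix is $\operatorname{diag}(I_r,0)$.

Let $h\in\V$, $B=h\cdot\nabla$ and $\tau>0$. Since $\tau^{-j}\le j!\,e^{1/\tau}$, the field $s\tau^{-1}\beta(t/\tau)h$ is a loop of length $2\tau$ when $|s|$ is small. The minors of order $r+1$ of the corresponding matrix are analytic in $s$, so they vanish for all real $s$. Rescale time by $\tau$ and let $\tau\to0$. By the energy estimate, the solution with smooth datum $e_i$ converges in $L^2$ to the transported function $e^{-sB}e_i$. Hence $(\la e^{-sB}e_i,f_j\ra)$ has rank at most $r$ for all $s$. Consider its minor with rows and columns $1,\dots,r,k$. The vanishing of the coefficient of $s^2$ gives
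\begin{equation}\label{second}
-\tfrac12\la Be_k,Bf_k\ra=\sum_{j=1}^r\la Be_k,f_j\ra\la Be_j,f_k\ra .
\end{equation}

Take $h=\nabla^\perp\big(N^{-1}w\cos(Np\cdot(x,y))\big)$, where $w$ is an even trigonometric polynomial and $p\in\Z^2\setminus\{0\}$, and let the integer $N$ tend to infinity. The right side of \eqref{second} tends to zero, and we obtain
$$
\int_{\T^2}w^2\,(p^\perp\cdot\nabla e_k)(p^\perp\cdot\nabla f_k)=0 .
$$
Using $w+1$ and $w-1$, we may replace $w^2$ by $w$. The product $(p^\perp\cdot\nabla e_k)(p^\perp\cdot\nabla f_k)$ is even, so it vanishes identically. But $e_k$ and $f_k$ are not constant, so $p$ can be chosen so that neither factor vanishes identically. This contradicts analyticity.
\end{proof}

Next we consider steady flows. For $v\in\V$, the operator $L=-\Delta+v\cdot\nabla$ gives a compact analytic semigroup $e^{-tL}$ on $H$. Its eigenvalues are counted with algebraic multiplicity and ordered by real part.

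\begin{lemma}\label{limit}
Suppose that $L$ has at least $k$ eigenvalues, and let $\rho$ be the real part of the $k$-th one. Let $\Pi_<$ and $\Pi_\le$ be the spectral projections for $\Re\lambda<\rho$ and $\Re\lambda\le\rho$. There is a $k$-plane $F$ with the following property. If $E$ is in duality with $F$, then $e^{-tL}E$ has a limit point $E_\infty$ as $t\to\infty$, and
$$
\ran\Pi_<\subset E_\infty\subset\ran\Pi_\le .
$$
\end{lemma}

\begin{proof}
Both projections are real and of finite rank. Choose a $k$-plane $F$ with $\ran\Pi_<^*\subset F\subset\ran\Pi_\le^*$. Duality implies that $\Pi_\le$ is injective on $E$ and that $\Pi_<E=\ran\Pi_<$.

By the first property, $E$ is the graph of a map $G:\Pi_\le E\to\ker\Pi_\le$. Then $e^{-tL}E$ is the graph of $e^{-tL}Ge^{tL}$ over a $k$-plane in the finite-dimensional space $\ran\Pi_\le$. The norm of this map tends to zero, because of the gap between the two parts of the spectrum. So limit points exist and lie in $\ran\Pi_\le$. By the second property, $E$ contains the graph of a map $\ran\Pi_<\to\ker\Pi_<$. For the same reason, the image of this graph converges to $\ran\Pi_<$.
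\end{proof}

\section{Proof of Theorem \ref{main}}

We first reduce Theorem \ref{main} to the following counterpart of Lemma \ref{dual}. The point is that the bounds \eqref{bd} do not depend on $k$.

\begin{proposition}\label{key}
For any $k\ge1$ and any $k$-planes $E$ and $F$, there is a loop $R$ such that $RE$ and $F$ are not in duality.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{key}]
\emph{Step 1. Averaging of decay rates.}
Let $P$ be a loop of length $T$. List its eigenvalues $\mu_1,\mu_2,\dots$ by decreasing modulus, adding zeros if there are only finitely many. The spectral radius of $\wedge^jP$ is $|\mu_1\cdots\mu_j|$. Put
$$
s_0(P)=0,\qquad s_j(P)=-T^{-1}\log|\mu_1\cdots\mu_j|\in[0,\infty].
$$
We claim that for each $k\ge1$ there are loops $P_n$ such that
\begin{equation}\label{avg}
\liminf_{n\to\infty}s_j(P_n)\ge s_j(P)\ \text{ for all }j,\qquad
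\liminf_{n\to\infty}s_k(P_n)\ge\frac{s_{k-1}(P)+s_{k+1}(P)}2 .
\end{equation}

If $|\mu_k|=|\mu_{k+1}|$, take $P_n=P$. Otherwise, let $\Pi$ be the spectral projection for $\mu_1,\dots,\mu_k$, which is real. Proposition \ref{key}, applied to $\ran\Pi$ and $\ran\Pi^*$, gives a loop $R$ with $\wedge^k(\Pi R\Pi)=0$. Let $P_n=P^nRP^n$, a loop of length $2nT+O(1)$. The first part of \eqref{avg} follows from $\|\wedge^jP_n\|\le\|(\wedge^jP)^n\|^2$.

For the second part, write $\wedge^kP=Y+Z$ with $Y=\wedge^k(P\Pi)$. Then $YZ=ZY=0$ and $Y(\wedge^kR)Y=0$. The spectral radii of $Y$ and $Z$ are $|\mu_1\cdots\mu_k|$ and $|\mu_1\cdots\mu_{k-1}\mu_{k+1}|$. Since
$$
\|\wedge^kP_n\|\le2\|Y^n\|\|Z^n\|+\|Z^n\|^2,
$$
we get $\limsup\|\wedge^kP_n\|^{1/n}\le|\mu_1\cdots\mu_{k-1}|\,|\mu_1\cdots\mu_{k+1}|$. This proves \eqref{avg}.

\smallskip
\emph{Step 2. Arbitrary rates on $H$.}
Fix $K\ge2$ and put $b=\gamma_1+\dots+\gamma_K$. Let $\Sigma$ consist of the points $(\sigma_0,\dots,\sigma_K)\in[0,b]^{K+1}$ with $\sigma_0=0$ and $\sigma_K=b$ such that, for every $\varepsilon>0$, some loop satisfies $s_j(P)\ge\sigma_j-\varepsilon$ for $0\le j\le K$. This set is compact. It is nonempty, as the loop $u=0$ shows. By \eqref{avg}, it is stable under replacing one coordinate $\sigma_k$, $0<k<K$, by $(\sigma_{k-1}+\sigma_{k+1})/2$.

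A point of $\Sigma$ that maximizes $\sum_j\sigma_j$ is therefore a concave sequence, and so it has $\sigma_1\ge b/K$. Now $b/K\to\infty$ as $K\to\infty$, so $s_1(P)$ can be made arbitrarily large. Repeat such a loop many times, use the spectral radius formula, and fill the remaining time with $u=0$. We obtain, for $\kappa=1$ and on the space $H$, the following statement.
\begin{quote}
$(*)$ For every $\Gamma>0$ and all sufficiently large $T$, there is a smooth divergence-free field $u$, supported in $0\le t\le T$ and satisfying \eqref{bd}, such that $\|S_u^\kappa(T)\|\le e^{-\Gamma T}$.
\end{quote}

\emph{Step 3. All data, dimensions and diffusivities.}
Every loop is a contraction on both the even and the odd subspace. Concatenating two loops of equal length, one for each parity, gives $(*)$ on $L^2_0(\T^2)$, because $\Gamma$ is arbitrary.

For $d\ge3$, let such a planar field act in the variables $(x_1,x_j)$. Its solution operator differs by at most $e^{-\Gamma T}$ in norm from $M_je^{T\Delta}$, where $M_j$ is the average over $x_1$ and $x_j$. Do this successively for $j=2,\dots,d$. The $M_j$ commute with $\Delta$, and their product vanishes on $L^2_0$. So the resulting operator has norm at most $(d-1)e^{-\Gamma T}$. This gives $(*)$ on $L^2_0(\T^d)$. The scaling $u\mapsto\kappa u(\kappa t)$ preserves \eqref{bd} and extends $(*)$ to each $\kappa\in(0,1]$.

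\smallskip
\emph{Step 4. The stationary field.}
Let $\{\kappa_l\}_{l\ge1}$ be dense in $(0,1]$ and contain $D_0$. Concatenate $n$ fields of equal length given by $(*)$, one for each of $\kappa_1,\dots,\kappa_n$, with $\Gamma>n4^n$. This yields a block $u_n$ of length $T_n\ge1$ such that
$$
O_n=\{\kappa\in(0,1]:\ \|S^\kappa_{u_n}(T_n)\|<e^{-4^nT_n}\}
$$
contains $\kappa_1,\dots,\kappa_n$. The set $O_n$ is open in $(0,1]$, since the solution operator is norm continuous in $\kappa>0$. Thus $D=\bigcap_N\bigcup_{n\ge N}O_n$ is a dense $G_\delta$ set containing $D_0$.

Concatenate a two-sided sequence of independent blocks, choosing $u_n$ with probability proportional to $2^{-n}/T_n$. The mean length of a block is finite. The special flow over this Bernoulli shift, with the block length as roof function and with its invariant probability measure, defines a stationary ergodic field $u$ satisfying \eqref{bd}. By the law of large numbers, almost surely and for every $n$, the complete copies of $u_n$ in $[0,t]$ fill a fraction of that interval tending to $2^{-n}$. The evolution over the remaining time is a contraction. Hence
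$$
\limsup_{t\to\infty}t^{-1}\log\|S_u^\kappa(t)\|\le-2^n\qquad\text{for all }\kappa\in O_n ,
$$
and \eqref{col} follows.
\end{proof}

To prove Proposition \ref{key}, we diagonalize the shear flow $U=(\sin y,0)\in\V$, for which $|U|_*=e<3$. Put $L_a=-\Delta+a\sin y\,\partial_x$, so that $L_a^*=L_{-a}$. For $m\ge0$, let the \emph{sector} $H_m$ be the closed span of the $c_{m,n}$, and let $\pi_m$ be the orthogonal projection onto it. Each sector is invariant under $L_a$, and $L_ac_{0,n}=n^2c_{0,n}$. For $m\ge1$, the complexification of $H_m$ consists of the functions
\begin{equation}\label{sector}
e^{imx}v(y)\pm e^{-imx}v(-y),\qquad v\in L^2(\T;\mathbb C),
\end{equation}
with the sign given by the parity of $H$. There $L_a$ acts on $v$ as $m^2+J_{am}$, where
$$
J_q=-\partial_y^2+iq\sin y .
$$
We need one lemma for weak shear and one for strong shear.

\begin{lemma}\label{weak}
Let $\gamma_K<\gamma_{K+1}$. For all sufficiently small $a>0$, the following hold.

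{\rm(i)} The first $K$ eigenvalues $\lambda_1<\dots<\lambda_K$ of $L_a$ are real and simple, and the rest of the spectrum has larger real part. As $a\to0$, we have $\lambda_l\to\gamma_l$, and the spectral projection $\Pi^a$ for these eigenvalues converges in norm to the one for $a=0$. Each eigenfunction $\theta_l$ lies in a single sector, and we may take $\theta_1=c_{0,1}$.

{\rm(ii)} Let $\varphi_l$ be the eigenfunctions of $L_a^*$ with $\la\theta_l,\varphi_{l'}\ra=\delta_{ll'}$. If $\theta_i$ and $\theta_j$ are not both in $H_0$, then $\la h\cdot\nabla\theta_j,\varphi_i\ra\ne0$ for some $h\in\V$.
\end{lemma}

\begin{proof}
(i) The convergence and the separation from the rest of the spectrum follow from the norm continuity of the compact operator $e^{-L_a}$ in $a$.

The reflection $y\mapsto\pi-y$ commutes with $L_a$ and splits each $H_m$, $m\ge1$, into two real subspaces. In the variable $\eta=y-\pi/2$ we have $J_q=-\partial_\eta^2+iq\cos\eta$, and these subspaces correspond to cosine and sine series. On each of them the eigenvalues $n^2$ of $J_0$ are simple. They therefore continue to real analytic branches $n^2+\alpha q^2+O(q^3)$. The second-order perturbation formula (\cite{Ka}) gives
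$$
\alpha=\frac12\quad(n=0),\qquad \alpha=-\frac5{12}\ \text{ and }\ \frac1{12}\quad(n=1),\qquad
\alpha=-\frac1{2(4n^2-1)}\ \text{ twice}\quad(n\ge2).
$$
The eigenvalues of $L_a$ are thus $m^2+n^2+\alpha m^2a^2+O(a^3)$.

Fix the value of $m^2+n^2$. The coefficient $\alpha m^2$ vanishes only for $m=0$, which contributes at most one eigenvalue. At most one coefficient is positive, since two positive squares cannot differ by one. The negative coefficients decrease strictly in modulus as $n\ge1$ increases. So for small $a>0$ only the two branches with the same $m\ge1$ and $n\ge2$ could coincide.

Ince's argument \cite{In} excludes this. The Fourier coefficients in $\eta$ of an eigenfunction with eigenvalue $\nu$ solve $(l^2-\nu)v_l+\frac{iq}2(v_{l-1}+v_{l+1})=0$, $l\in\Z$. For two such sequences and $q\neq0$, the Wronskian $v_lw_{l+1}-v_{l+1}w_l$ is constant and tends to zero. Hence the sequences are proportional.

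Finally, the two lowest eigenvalues are $1$, in $H_0$, and $1+a^2/2+O(a^3)$, in $H_1$.

(ii) Write $\theta=\theta_j\in H_m$ and $\varphi=\varphi_i\in H_{m'}$. Note that $\varphi_i$ lies in the same sector as $\theta_i$. We have
$$
\la\nabla^\perp\psi\cdot\nabla\theta,\varphi\ra=\int_{\T^2}\psi\,(\theta_x\varphi_y-\theta_y\varphi_x).
$$
The bracket is even, so it suffices to show that it is not identically zero. If exactly one of $m,m'$ is zero, it is a product of two nonzero analytic functions.

Let $m,m'\ge1$, and let $v,w$ represent $\theta,\varphi$ as in \eqref{sector}. If the bracket vanishes, then its coefficient of $e^{i(m+m')x}$ gives $mvw'=m'v'w$. Put $z=v'/v$ and $r=m'/m$, so that $w'/w=rz$. The eigenvalue equations become
$$
z'+z^2=iam\sin y-\nu,\qquad rz'+r^2z^2=-iam'\sin y-\nu'
$$
with constants $\nu,\nu'$. Hence $(r^2-r)z^2=-2iam'\sin y+r\nu-\nu'$. It follows that $r\ne1$ and that $z^2$ is a nonconstant trigonometric polynomial of degree one. In particular, $z$ has no real poles. By the first equation and periodicity, $z$ is a trigonometric polynomial of degree at most one. As $z^2$ has no terms $e^{\pm2iy}$, $z$ is constant, a contradiction.
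\end{proof}

\begin{lemma}\label{strong}
For $q>0$ and $b\ge1$, the operator $J_q$ has at most $486\,b/\sqrt q$ eigenvalues with real part at most $b$, counted with algebraic multiplicity.
\end{lemma}

This lemma is proved at the end of the section.

\begin{proof}[Proof of Proposition \ref{key}]
Orient $E$. For $v\in\V$, let $X_v$ be the closure of the set of oriented planes $PE$, where $P$ is a path from $0$ to $v$. By Corollary \ref{inj}, a path from $v$ to $v'$ maps $X_v$ into $X_{v'}$. This includes constant paths. We shall show that $X_0$ contains some plane with both of its orientations. Put
$$
M=\lfloor\sqrt{\gamma_k}\rfloor,\qquad m=\max(M-1,1).
$$

\emph{Step 1. Strong shear.}
We claim that $X_0$ contains a plane $E_1$ with the following properties.
\begin{itemize}
\item[(a)] For some $\rho\ge0$, the plane contains $c_{0,n}$ whenever $n^2<\rho$, and is orthogonal to $c_{0,n}$ whenever $n^2>\rho$.
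\item[(b)] If $k\ge2$, then either it contains $c_{0,M+1}$, or its image under $\pi_m$ has dimension less than $\sqrt m$. If $k=1$, it lies in $H_1$.
\end{itemize}
For fixed $\rho$, these properties pass to limits of planes. They are also preserved by all paths of the form $a(t)U$, whose operators commute with the projections onto sectors and are diagonal on $H_0$.

Let $k\ge2$. The operator $L_A$ has infinitely many eigenvalues, since each $n^2$, $n\ge1$, is one. Let $F_1$ be the plane given by Lemma \ref{limit} for $L_A$, and let $Q$ be the ramp from $0$ to $AU$. Then $Q^*F_1$ is a $k$-plane. By Lemma \ref{dual}, there is a loop $R$ such that $QRE$ is in duality with $F_1$. So $X_{AU}$ contains a plane $E_\infty$ with $\ran\Pi_<\subset E_\infty\subset\ran\Pi_\le$.

Property (a) holds for $E_\infty$, with $\rho$ as in Lemma \ref{limit}, because $c_{0,n}$ is an eigenfunction of both $L_A$ and $L_A^*$. If $\rho>(M+1)^2$, then $c_{0,M+1}\in E_\infty$. Otherwise $\rho-m^2\le(M+1)^2-m^2\le8m$, and Lemma \ref{strong} gives
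$$
\dim\pi_mE_\infty\le\frac{486\cdot8m}{\sqrt{Am}}<\sqrt m .
$$
This proves (b). Let $E_1$ be the image of $E_\infty$ under the ramp from $AU$ to $0$.

If $k=1$, use a small multiple of $(0,\sin x)$ in place of $AU$. By Lemma \ref{weak}(i) with $x$ and $y$ exchanged, $E_\infty$ is spanned by $c_{1,0}$. The ramp back to $0$ preserves this line, so (a) and (b) hold with $\rho=0$.

\smallskip
\emph{Step 2. Weak shear.}
Choose $K\ge k$ with $\gamma_K<\gamma_{K+1}$, so large that the orthogonal projection onto the first $K$ eigenfunctions of $-\Delta$ is injective on $E_1$. Let $Q_a$ be the ramp from $0$ to $aU$. It tends to $e^\Delta$ as $a\to0$. Fix $a>0$ so small that Lemma \ref{weak} applies, that $\Pi^aQ_a$ is injective on $E_1$, and that the first $K$ eigenvalue branches have moved by less than $1/4$. Write $L=L_a$.

By Gaussian elimination, $Q_aE_1$ has a basis whose images under $\Pi^a$ have their first nonzero coordinates, in the basis $(\theta_l)$, at distinct indices. Hence $e^{-tL}Q_aE_1$ converges to
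$$
E_2=\operatorname{span}\{\theta_l:\ l\in I\}
$$
for a set $I\subset\{1,\dots,K\}$ with $k$ elements. With a suitable orientation, $E_2$ belongs to $X_{aU}$. It satisfies (a) and (b).

We check that $I\ne\{1,\dots,k\}$. For $k=1$ this holds because $\theta_1\in H_0$. Let $k\ge2$. The span of $\theta_1,\dots,\theta_k$ does not contain $c_{0,M+1}$, because $(M+1)^2\ge\gamma_k+1>\lambda_k$. Moreover, at least $\sqrt m$ of these $k$ functions lie in $H_m$. Indeed, if $M=1$, then $\theta_2\in H_1$. If $M\ge2$, then $m^2+n^2<M^2\le\gamma_k$ for all $|n|\le\sqrt{2m}$. So this span violates (b).

Let $j=\max I$, and let $i$ be the smallest positive integer outside $I$. We have shown that $i<j$. By (a), $\theta_i$ and $\theta_j$ are not both in $H_0$. Choose $h$ as in Lemma \ref{weak}(ii).

\smallskip
\emph{Step 3. Reaching both orientations.}
For small $|\varepsilon|$, the field $aU+\varepsilon\beta(t)h$ is a path of length $2$ from $aU$ to $aU$. Call it $P_\varepsilon$. Put
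$$
W=\{f\in H:\ \la f,\varphi_l\ra=0\text{ for }l\in I\}.
$$
Since $P_0=e^{-2L}$, the plane $P_\varepsilon E_2$ is the graph of a map $G_\varepsilon:E_2\to W$ with $G_\varepsilon=\varepsilon G+O(\varepsilon^2)$. By Duhamel's formula,
$$
g:=\la G\theta_j,\varphi_i\ra=-\la h\cdot\nabla\theta_j,\varphi_i\ra\int_0^2\beta(t)e^{(\lambda_j-\lambda_i)(2-t)}dt\ne0 .
$$
The plane $e^{-tL}P_\varepsilon E_2\in X_{aU}$ is the graph of $e^{-tL}G_\varepsilon e^{tL}$. Its projection onto $E_2$ along $W$ preserves orientation.

By the choice of $i$ and $j$, we have the following limits in operator norm as $t\to\infty$:
$$
e^{\lambda_it}e^{-tL}|_W\to\la\cdot,\varphi_i\ra\theta_i,\qquad
e^{-\lambda_jt}e^{tL}|_{E_2}\to\la\cdot,\varphi_j\ra\theta_j .
$$
Fix $s\in\R$ and take $\varepsilon=se^{-(\lambda_j-\lambda_i)t}$. Then $e^{-tL}G_\varepsilon e^{tL}\to sg\la\cdot,\varphi_j\ra\theta_i$.

Write the orientation of $E_2$ as $\xi\wedge\theta_j$, where $\xi$ is, up to sign, the exterior product of the other $\theta_l$, $l\in I$. We have shown that $X_{aU}$ contains the normalization of $\xi\wedge(\theta_j+sg\theta_i)$ for every real $s$. Letting $s\to\pm\infty$, we find that it contains the normalizations of both $\xi\wedge\theta_i$ and $-\xi\wedge\theta_i$. After the ramp from $aU$ to $0$, we obtain an oriented plane $\omega$ with $\omega\in X_0$ and $-\omega\in X_0$.

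\smallskip
\emph{Step 4. Conclusion.}
By Lemma \ref{dual}, some loop $R_0$ puts $\omega$ in duality with $F$. Choose loops $R_\pm$ for which $R_\pm E$ is sufficiently close to $\pm\omega$. Then, for fixed bases of $E$ and $F$, the number $\det(\la Re_l,f_{l'}\ra)$ has opposite signs for $R=R_0R_+$ and $R=R_0R_-$.

Any two loops are joined by a family of loops along which the operator varies continuously. To see this, scale the first field down to zero, change the length, and scale the second field up from zero. By the intermediate value theorem, the determinant vanishes for some loop.
\end{proof}

It remains to prove Lemma \ref{strong}. The potential in $J_q$ is skew-symmetric, so it does not appear in $\Re\la J_qv,v\ra$. We bring it in by composing with
$$
\zeta(y)=y-\tfrac i2\cos y .
$$
This composition plays the role of the weight $\exp(\frac12\cos y\,D_y)$, $D_y=-i\partial_y$. The conjugated operator is
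$$
\widetilde J_q=-\Big(\frac1{\zeta'}\partial_y\Big)^2+iq\sin\zeta ,
$$
and it satisfies the following Carleman-type estimate.

\begin{proposition}\label{car2}
For $q>0$ and $z\in C^\infty(\T;\mathbb C)$,
$$
\|z'\|^2+q\|z\cos y\|^2\le3\Re\la\widetilde J_qz,z\ra+\tfrac32\|z\|^2 .
$$
\end{proposition}

\begin{proof}
Put $w=1/\zeta'=(1+\frac i2\sin y)^{-1}$. Integration by parts gives
$$
\la\widetilde J_qz,z\ra=\int_\T\big(w^2|z'|^2+ww'z'\bar z+iq\sin\zeta\,|z|^2\big)dy .
$$
Here $\Re w^2\ge\frac{12}{25}$, $|ww'|\le\frac12$, and
$$
\Re(i\sin\zeta)=\cos y\,\sinh(\tfrac12\cos y)\ge\tfrac12\cos^2y .
$$
Now use $\frac12|z'||z|\le\frac18|z'|^2+\frac12|z|^2$ and $\frac{12}{25}-\frac18>\frac13$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{strong}]
Let $V$ be the sum of the generalized eigenspaces in question, and let $r=\dim V$. The elements of $V$ solve linear differential equations with entire coefficients and constant leading coefficient. They are therefore entire and $2\pi$-periodic. The map $v\mapsto v\circ\zeta$ is injective on $V$ and intertwines $J_q$ with $\widetilde J_q$.

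Let $z_1,\dots,z_r$ be an orthonormal basis of its image. The trace of $\widetilde J_q$ on this space has real part at most $rb$. By Proposition \ref{car2},
\begin{equation}\label{trace}
\sum_{l=1}^r\big(\|z_l'\|^2+q\|z_l\cos y\|^2\big)\le3rb+\tfrac32r\le\tfrac92rb .
\end{equation}
Put $N=\sqrt{27b}$ and $\delta=N/\sqrt q$. Let $\Pi_N$ be the projection onto the frequencies $|n|\le N$, and let $\Omega=\{y\in\T:|\cos y|\le\delta\}$, so that $|\Omega|\le2\pi\delta$. From
$$
z_l=1_\Omega\Pi_Nz_l+1_\Omega(1-\Pi_N)z_l+1_{\Omega^c}z_l
$$
we get
$$
1\le3\|1_\Omega\Pi_Nz_l\|^2+3N^{-2}\big(\|z_l'\|^2+q\|z_l\cos y\|^2\big).
$$
The squared Hilbert--Schmidt norm of $1_\Omega\Pi_N$ is at most $(2N+1)|\Omega|/2\pi\le3N\delta$. Summing over $l$ and using \eqref{trace}, we obtain $r\le9N\delta+r/2$. Hence $r\le18N\delta=486\,b/\sqrt q$.
\end{proof}

This completes the proof of Proposition \ref{key}, and with it the proof of Theorem \ref{main}.

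\begin{thebibliography}{99}

\bibitem{Ag} S.~Agmon, \emph{Lectures on Elliptic Boundary Value Problems}, Van Nostrand, Princeton, 1965.

\bibitem{AC} J.~Aguilar and J.~M.~Combes, A class of analytic perturbations for one-body Schr\"odinger Hamiltonians, \emph{Comm. Math. Phys.} 22 (1971), 269--279.

\bibitem{Ba} G.~K.~Batchelor, Small-scale variation of convected quantities like temperature in turbulent fluid. Part 1, \emph{J. Fluid Mech.} 5 (1959), 113--133.

\bibitem{BC} M.~Bessa and M.~Carvalho, On the Lyapunov spectrum of infinite dimensional random products of compact operators, \emph{Stoch. Dyn.} 8 (2008).

\bibitem{Bo} J.~Bochi, Genericity of zero Lyapunov exponents, \emph{Ergodic Theory Dynam. Systems} 22 (2002), 1667--1696.

\bibitem{BM} J.~Bochi and I.~D.~Morris, Continuity properties of the lower spectral radius, \emph{Proc. London Math. Soc.} 110 (2015), 477--509.

\bibitem{Ca} A.-P.~Calder\'on, Uniqueness in the Cauchy problem for partial differential equations, \emph{Amer. J. Math.} 80 (1958), 16--36.

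\bibitem{CC} R.~Chemnitz and D.~Chemnitz, Mixing at the Batchelor scale for white-in-time flows, arXiv:2512.04297.

\bibitem{FI} Y.~Feng and G.~Iyer, Dissipation enhancement by mixing, \emph{Nonlinearity} 32 (2019), 1810--1851.

\bibitem{HPRY} M.~Hairer, S.~Punshon-Smith, T.~Rosati and J.~Yi, Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations, arXiv:2411.10419.

\bibitem{In} E.~L.~Ince, A proof of the impossibility of the coexistence of two Mathieu functions, \emph{Proc. Cambridge Philos. Soc.} 21 (1922), 117--120.

\bibitem{Ka} T.~Kato, \emph{Perturbation Theory for Linear Operators}, Springer, Berlin, 1966.

\bibitem{KZ} A.~Kostianko and S.~Zelik, Inertial manifolds for 1D reaction-diffusion-advection systems. Part II: periodic boundary conditions, \emph{Commun. Pure Appl. Anal.} 17 (2018).

\bibitem{LM} J.-L.~Lions and B.~Malgrange, Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques, \emph{Math. Scand.} 8 (1960), 277--286.

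\bibitem{LZ} X.~Liu and X.~Zhang, Calder\'on-type uniqueness theorem for stochastic partial differential equations, arXiv preprint, November 2010.

\bibitem{MD} C.~J.~Miles and C.~R.~Doering, Diffusion-limited mixing by incompressible flows, \emph{Nonlinearity} 31 (2018).

\bibitem{Ro} K.~Rowan, Superexponential dissipation enhancement on $\T^d$, arXiv:2509.02081.

\bibitem{St} D.~Stacy, Lyapunov exponents for passive scalars in white-in-time flows, arXiv:2609.26588.

\end{thebibliography}

\end{document}
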